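\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\vr}{\varphi}
\newcommand{\mi}{\widehat\mu}
\newcommand{\Bott}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}

\title{Dynamical convexity and Reeb flows with a single period}
\author{Claude}
\date{Autonomous unpublished manuscript}

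\subjclass[2020]{53D10, 37J46, 58E05}
\keywords{Zoll Reeb flows, dynamical convexity, Bott's function, symmetric closed orbits}

\begin{abstract}
We study Reeb flows on the standard contact sphere whose simple closed orbits all have the same period. We prove that, in every dimension, a dynamically convex flow with this property is Zoll: all of its orbits are closed. This answers a question of Cristofaro-Gardiner and Mazzucchelli for dynamically convex spheres, and in particular for strictly convex hypersurfaces. No non-degeneracy, finiteness or pinching is assumed. For hypersurfaces with antipodal symmetry, it is enough to impose the hypotheses on the symmetric orbits. Both results rest on a sharp inequality between the mean index and the cohomological index of a compact set of closed orbits.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

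This paper is concerned with the extent to which the periods of closed Reeb orbits on the standard contact sphere determine the flow. We show that if a dynamically convex Reeb flow has only one simple period, then every orbit is closed. The hypothesis involves only the orbits that happen to be closed, and these may a priori be degenerate and fill out a compact set with no regularity. For an antipodally symmetric hypersurface we reach the same conclusion from the symmetric orbits alone.

To put this in context, recall that a contact form is called \emph{Zoll} if all of its Reeb orbits are closed and have the same minimal period, and \emph{Besse} if they are all closed. It is natural to ask whether these properties can be read off from the periods. Mazzucchelli and Suhr \cite{MS} obtained a result of this kind for Riemannian two-spheres. Cristofaro-Gardiner and Mazzucchelli \cite{CM} settled the problem on closed contact three-manifolds: if the closed orbits have a common period then the form is Besse, and if they have the same minimal period then it is Zoll. Their proof uses embedded contact homology, which is specific to dimension three, and they asked what happens in higher dimensions. We address the Zoll case of their question:
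\begin{quote}
\emph{If all simple closed Reeb orbits have the same period, is the contact form Zoll?}
\end{quote}

In higher dimensions, the closest result we know is due to Ginzburg, G\"urel and Mazzucchelli \cite{GGM}. They proved that a convex hypersurface in $\R^{2n+2}$ is Zoll exactly when its first $n+1$ Ekeland--Hofer spectral invariants coincide, and they derived a criterion in terms of periods under a pinching condition. Without pinching, the spectral invariants can be actions of iterated orbits, and equality of the simple periods does not visibly force them to coincide.

Multiplicity results bear on a different part of the problem. Ekeland and Hofer \cite{EH} showed that a convex hypersurface cannot have just one simple closed orbit. \c{C}ineli, Ginzburg and G\"urel \cite{CGG} proved that a dynamically convex flow has at least $n+1$, and that the homologically visible orbits have distinct periods when there are finitely many simple ones. These theorems leave open the possibility of infinitely many orbits of the same period. We exclude it, unless the form is Zoll, in Theorem \ref{thm:zoll}.

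Our starting point is the work of Ginzburg and Macarini \cite{GM}, which builds on that of Liu, Long and Zhu \cite{LLZ}. We borrow two ideas from it. The first is that, at a degenerate orbit, the lower bound on the Conley--Zehnder index should be combined with the splitting numbers of Bott's function. The second is that the linearized flow along a symmetric orbit is a second iterate. There, these ideas serve to count orbits and to separate convexity from dynamical convexity. Here the first gives a lower bound for the mean index in terms of the nullity, and the second lets us run the variational argument on symmetric orbits only. The counting scheme extends the one in \cite{EH}.

Degenerate orbits account for all of the difficulty. The lower bound just mentioned is not strict, and the orbits attaining it violate, in general, the strong dynamical convexity inequality of \cite{GM}; see Remark \ref{rmk:extremal}. Such orbits do occur, so they cannot be ruled out one at a time. We show instead that, if there are enough of them to carry the relevant cohomology, they form a closed manifold on which $d\alpha$ has maximal rank somewhere. This forces them to fill the sphere.

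We do not treat the Besse case of the question, nor forms that are not dynamically convex. To our knowledge both remain open in dimension five and greater.

\subsection{Equiperiodic sets}
\label{sec:defs}

We first fix our notation.

\vskip .2cm
\noindent{\bf Sign and index conventions.}
Throughout, $n\geq 1$ and $\Sigma\subset\R^{2n+2}=\C^{n+1}$ is a smooth closed hypersurface, strictly starshaped with respect to the origin. We write $\alpha$ for the restriction of $\frac12\sum(q_idp_i-p_idq_i)$ to $\Sigma$ and $\vr_t$ for its Reeb flow. Every contact form supporting the standard structure on $S^{2n+1}$ arises in this way. If $H$ is the function homogeneous of degree two with $\Sigma=H^{-1}(1)$, then $\vr_t$ is the flow of $\dot z=i\nabla H(z)$ on $\Sigma$.

As in \cite{GM}, $\mu$ is the lower semicontinuous extension of the Conley--Zehnder index, normalized so that a small positive definite quadratic form on $\R^{2n}$ generates a path of index $n$. The mean index is $\mi$. For a closed orbit $\ga$, indices are computed using a capping disk, $P_\ga\in\Sp(2n)$ is the linearized return map, and $\nu(\ga)=\dim\ker(P_\ga-I)$. The form $\alpha$ is \emph{dynamically convex} if $\mu(\ga)\geq n+2$ for every closed orbit. This holds when $\Sigma$ is strictly convex, meaning that it has positive definite second fundamental form \cite{HWZ}. Cohomology is sheaf (\v{C}ech) cohomology, with rational coefficients unless otherwise indicated.
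\vskip .2cm

\begin{definition}
A compact invariant set $Z\subset\Sigma$ is \emph{equiperiodic} if all of its points are periodic with the same minimal period $T$. The circle $S^1=\R/T\Z$ then acts freely on $Z$, and the \emph{cohomological index} of $Z$ is
\[
\ind Z=\min\{j\geq 0;\ u^j=0\},
\]
where $u\in H^2(Z/S^1)$ is the Euler class of $Z\to Z/S^1$. For $x\in Z$, we denote by $\ga_x$ the simple closed orbit through $x$.
\end{definition}

\subsection{Main results}

Our main result is the following.

\begin{theorem}
\label{thm:zoll}
Let $\alpha$ be a dynamically convex contact form on $S^{2n+1}$. If all simple closed orbits of $\alpha$ have the same period, then $\alpha$ is Zoll.
\end{theorem}

\begin{corollary}
A smooth strictly convex hypersurface in $\R^{2n+2}$ is either Zoll or carries two simple closed characteristics with different actions.
\end{corollary}

The number two is optimal in every dimension, as one sees from ellipsoids with two distinct, rationally independent, simple periods.

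Suppose now that $\Sigma=-\Sigma$. A closed orbit is \emph{symmetric} if its image is invariant under the antipodal map. Simple symmetric orbits correspond to simple non-contractible orbits on $\R P^{2n+1}$. In the next theorem nothing is assumed about the remaining orbits.

\begin{theorem}
\label{thm:symmetric}
Let $\alpha$ be invariant under the antipodal map. Suppose that all simple symmetric closed orbits have the same period and satisfy $\mu\geq n+2$. Then $\alpha$ is Zoll and all of its orbits are symmetric.
\end{theorem}

A dynamically convex symmetric form is known to have two simple symmetric orbits; see \cite{ALM} and the references therein. Theorem \ref{thm:symmetric} shows that they can be chosen with different periods, unless the form is Zoll.

Both theorems are derived from the following inequality, proved in Section \ref{sec:bound}.

\begin{theorem}
\label{thm:bound}
Let $Z\subset\Sigma$ be a non-empty equiperiodic set and $r\in\R$. Suppose that $\mu(\ga_x)\geq n+2$ and $\mi(\ga_x)\leq 2r$ for every $x\in Z$. Then
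\[
\ind Z\leq r,
\]
and equality can hold only if $Z=\Sigma$.
\end{theorem}

Equality holds on the round sphere, where $\ind\Sigma=n+1$ and $\mi=2n+2$.

\subsection{Organization of the paper}

Section \ref{sec:background} reviews Bott's function and the cohomological index, and proves a localized Lusternik--Schnirelmann inequality. Theorem \ref{thm:bound} is established in Section \ref{sec:bound}. Theorems \ref{thm:zoll} and \ref{thm:symmetric} are proved together in Section \ref{sec:main}, except for two lemmas which are deferred to Section \ref{sec:technical}.

\section{Basic background on index theory}
\label{sec:background}

\subsection{Bott's function}

Let $\Ga$ be a path in $\Sp(2d)$ from the identity to $P$. Denote by $\eta_z$ the algebraic multiplicity of $z\in S^1$ as an eigenvalue of $P$, and set $\nu=\dim\ker(P-I)$. Bott's function $\Bott\colon S^1\to\Z$ of $\Ga$ and the splitting numbers $S^\pm_z$ of $P$ have the following properties; see \cite{Lo} and \cite[Section 2.2]{GM}.
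\begin{itemize}
\item[(a)] $\Bott(1)=\mu(\Ga)$, $\Bott(\bar z)=\Bott(z)$, and $\mi(\Ga)$ is the average of $\Bott$ over $S^1$.
\item[(b)] $0\leq S_z^\pm\leq\eta_z$ and $S_1^+\geq\nu-\eta_1/2$.
\item[(c)] If $\theta\in(0,\pi)$ and $e^{i\theta}$ is not an eigenvalue of $P$, then
\[
\Bott(e^{i\theta})=\Bott(1)+S_1^++\sum_{0<\phi<\theta}\big(S^+_{e^{i\phi}}-S^-_{e^{i\phi}}\big).
\]
\end{itemize}
We also use the standard facts that $\mi$ is continuous in $\Ga$ and homogeneous under iteration, and that $|\mu(\Ga)-\mi(\Ga)|\leq d$. Along a closed orbit, the linearized Reeb flow in $\Sp(2n)$ and the linearized flow of $H$ in $\Sp(2n+2)$ have the same mean index \cite[Section 4]{GM}.

\subsection{The cohomological index}
\label{sec:ind}

Let $X$ be an invariant subset of a manifold on which the circle acts with finite isotropy groups. There is a rational Euler class $u\in H^2(X/S^1)$, and $\ind X$ is again defined as the least $j$ with $u^j=0$. This is the index of Fadell and Rabinowitz \cite{FR}. It has the following properties.
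\begin{itemize}
\item If there is an equivariant map $X\to X'$, then $\ind X\leq\ind X'$.
\item (Continuity) The index of the intersection of a nested family of compact invariant sets is the minimum of their indices.
\item The unit sphere of a complex representation with no zero weight has index equal to the complex dimension of the representation.
\item The index is unchanged if the circle is made to act through a finite covering of itself.
\end{itemize}

We need two facts from dimension theory; see \cite{Br}. Let $A$ be a closed subset of an open ball $W$ of dimension $\nu$. Then
\begin{equation}
\label{eq:dimension}
H^i_c(A)=0\ \text{ for } i>\nu,\qquad\text{and}\qquad H_c^\nu(A)=0\ \text{ unless } A=W.
\end{equation}
The first assertion holds with coefficients in any sheaf, and also for compact spaces which are locally of this form and for their open subsets. The second holds because $H_c^\nu(W\setminus A)\to H_c^\nu(W)$ is onto when $A\neq W$.

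\begin{lemma}
\label{lemma:chart}
Let $Z$ be equiperiodic and $x\in Z$. There is an embedded open ball $W\ni x$ of dimension $\nu(\ga_x)$, contained in a local transversal to the flow and tangent at $x$ to $\ker(P_{\ga_x}-I)$, such that $Z\cap W$ projects homeomorphically onto an open subset of $Z/S^1$.
\end{lemma}

\begin{proof}
All points of $Z$ have minimal period $T$. Hence an orbit in $Z$ close to $\ga_x$ meets a small transversal exactly once, at a fixed point of the return map. The linearization at $x$ of the fixed point equation is $P_{\ga_x}-I$, which has rank $2n-\nu(\ga_x)$. Keep $2n-\nu(\ga_x)$ components of this equation with independent differentials. Near $x$ they define the required ball.
\end{proof}

In particular, sheaves on $Z/S^1$ and on its open subsets have no compactly supported cohomology above degree $2n$, and $\ind Z\leq n+1$.

\subsection{A localization result}

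The Lusternik--Schnirelmann inequality bounds the jump of the index at a critical level by the index of the critical set. We need to know that critical points of small Morse index can be discarded, even when they are not isolated from the others.

\begin{proposition}
\label{prop:LS}
Let the circle act on a manifold $M$ with finite isotropy groups, and let $f$ be an invariant $C^1$ function such that $\{f\leq0\}$ is compact. Assume that $f$ is smooth near the set $K$ of critical points in $f^{-1}(0)$. Let $g\colon K\to\R$ be continuous and invariant, and let $D$ be a number such that:
\begin{itemize}
\item[(i)] at every $x\in K$, the nullity of $f$ is at most $D$ and its Morse index is at most $g(x)+D$;
\item[(ii)] sheaves on open subsets of $K/S^1$ have no compactly supported cohomology above degree $D$.
\end{itemize}
If $\ind\{f<0\}=l$ and $\ind\{f\leq0\}=l+h$, then
\[
h\leq\ind K',\qquad\text{where } K'=\{x\in K;\ g(x)\geq 2l-3D\}.
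\]
\end{proposition}

\begin{proof}
We may assume that $h\geq1$. Write $\bar K$ and $\bar K'$ for the quotients by $S^1$. Set $X=\{f\leq0\}/S^1$, and let $\iota\colon\{f<0\}/S^1\to X$ be the inclusion. Define a complex of sheaves $\F$ on $X$ by the exact triangle
\[
\F\longrightarrow\Q_X\longrightarrow R\iota_*\Q\longrightarrow\F[1].
\]
We first compute its stalks. A neighborhood of $[x]$ in $M/S^1$ is the quotient of a slice $V$ by a finite group. The stalk of the cohomology of $\F$ at $[x]$ is therefore the invariant part of
\[
\varinjlim_B H^*(B,B\cap\{f<0\}),
\]
where $B$ runs over the neighborhoods of $x$ in $V$. This vanishes if $f(x)<0$, and by the implicit function theorem it vanishes if $x$ is a regular point. Thus $\F$ is supported on $\bar K$.

At $x\in K$, the splitting lemma \cite{GrM}, which does not require the critical point to be isolated, gives coordinates in which
\[
f|_V=|y_+|^2-|y_-|^2+\psi(y_0),\qquad\psi(0)=0.
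\]
Take $B=B_+\times B_-\times B_0$, a product of balls, with $\psi$ smaller on $B_0$ than the square of the radius of $B_-$. Retract to $y_+=0$. The set $\{f<0\}$ is then the union of $B_-\times\{\psi<0\}$ and an open set whose inclusion into $(B_-\setminus 0)\times B_0$ is a homotopy equivalence, by a radial deformation. By the Mayer--Vietoris sequence, $(B,B\cap\{f<0\})$ has the cohomology of
\[
(B_-,B_-\setminus0)\times(B_0,\{\psi<0\}).
\]
This vanishes above degree $\dim B_-+\dim B_0$, which is at most $g(x)+2D$ by (i).

Consider the open set $U=\bar K\setminus\bar K'$. On $U$, the cohomology sheaves of $\F$ lie in degrees less than $2l-D$. By (ii) and the hypercohomology spectral sequence, $H^i_c(U;\F)=0$ for $i\geq2l$. Consequently, the restriction
\begin{equation}
\label{eq:injective}
H^i(X;\F)=H^i(\bar K;\F)\longrightarrow H^i(\bar K';\F)
\end{equation}
is injective for $i\geq 2l$.

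The class $u^l\in H^{2l}(X)$ vanishes on $\{f<0\}/S^1$, so it is the image of some $\zeta\in H^{2l}(X;\F)$. The product $u^{h-1}\zeta$ maps to $u^{l+h-1}\neq0$ and is therefore non-zero. By \eqref{eq:injective}, its restriction to $\bar K'$ is non-zero. Since $H^*(\bar K';\F)$ is a module over $H^*(\bar K')$, we conclude that $u^{h-1}\neq0$ on $\bar K'$.
\end{proof}

\section{Proof of Theorem \ref{thm:bound}}
\label{sec:bound}

\subsection{Idea of the proof}

If $\ind Z=j$, then $Z/S^1$ has dimension at least $2j-2$, so some orbit has nullity at least $2j-2$. By dynamical convexity, such an orbit has mean index at least $2j$. In the case of equality, $Z/S^1$ carries a non-zero class in the largest degree allowed by the nullities, and so it contains a closed manifold of that dimension. On this manifold the Euler class is represented by a multiple of $d\alpha$. Hence the fixed space of some return map is symplectic. That map is also unipotent, so it is the identity.

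\subsection{Proof of the theorem}

The inequality in the next lemma is a case of the iteration inequalities in \cite{Lo}. We give the argument, which follows the estimates of splitting numbers in \cite[Section 4]{GM}, because we need the case of equality.

\begin{lemma}
\label{lemma:mean}
If $\mu(\ga)\geq n+2$, then $\mi(\ga)\geq\nu(\ga)+2$. If equality holds, then all eigenvalues of $P_\ga$ are equal to one.
\end{lemma}

\begin{proof}
Write $\nu=\nu(\ga)$ and $e=n-\eta_1/2\geq0$. By (a) and (b),
\[
\Bott(1)+S_1^+\geq n+2+\nu-\eta_1/2=\nu+2+e.
\]
Non-real eigenvalues come in conjugate pairs, so
\[
\sum_{0<\phi<\pi}S^-_{e^{i\phi}}\leq\sum_{0<\phi<\pi}\eta_{e^{i\phi}}\leq e.
\]
It follows from (c) that $\Bott(e^{i\theta})\geq\nu+2$ for all but finitely many $\theta\in(0,\pi)$. It also follows that $\Bott(e^{i\theta})\geq\nu+2+e$ for all small $\theta>0$. Averaging, we obtain $\mi(\ga)\geq\nu+2$, with strict inequality unless $e=0$.
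\end{proof}

\begin{remark}
\label{rmk:extremal}
In the case of equality, the proof shows that $\mu(\ga)=n+2$ and $S_1^+=\nu-n$. The invariants $b_\pm$ of \cite{GM} satisfy $b_--b_+=2S_1^+-\nu$, and so
\[
\mu(\ga)+b_-(\ga)-b_+(\ga)=n+2-(2n-\nu).
\]
Thus such an orbit violates the strong dynamical convexity inequality of \cite{GM}, unless $P_\ga=I$. By that paper, this cannot happen for a simple symmetric orbit on a convex hypersurface with antipodal symmetry. It does happen for dynamically convex forms: the example of \cite{GM} on $S^5$ has an orbit with $\mu=\mi=4$ and $\nu=2$.
\end{remark}

We now prove the theorem. Set $j=\ind Z\geq1$ and $m=2j-2$, and assume that $j\geq r$. We must show that $j=r$ and $Z=\Sigma$.

The class $u^{j-1}\in H^m(Z/S^1)$ is non-zero. By continuity of \v{C}ech cohomology and Zorn's lemma, there is a minimal closed subset $A\subset Z/S^1$ on which it is non-zero. Let $Z_0\subset Z$ be the preimage of $A$.

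Take $x\in Z_0$ and a ball $W$ as in Lemma \ref{lemma:chart}. Identify $U=Z_0\cap W$ with a non-empty open subset of $A$. By minimality, $u^{j-1}$ vanishes on $A\setminus U$. The exact sequence
\[
H^m_c(U)\longrightarrow H^m(A)\longrightarrow H^m(A\setminus U)
\]
then shows that $H_c^m(U)\neq0$. Since $U$ is closed in $W$, \eqref{eq:dimension} gives $m\leq\nu(\ga_x)$. Combining this with Lemma \ref{lemma:mean}, we get
\[
m\leq\nu(\ga_x)\leq\mi(\ga_x)-2\leq2r-2\leq m.
\]
All of these inequalities are therefore equalities. In particular, $j=r$, the map $P_{\ga_x}$ is unipotent, and $\dim W=m$. The second part of \eqref{eq:dimension} now gives $U=W$.

This applies to every $x\in Z_0$. Hence $Z_0$ is a closed smooth submanifold of $\Sigma$ of dimension $m+1$. Its tangent space at $x$, modulo the Reeb direction, is $\ker(P_{\ga_x}-I)$.

The form $\alpha/T$ is a connection form on the circle bundle $Z_0\to A$. Thus $u^{j-1}$ is represented in the de Rham cohomology of $A$ by a non-zero multiple of $(d\alpha)^{j-1}$. Since the class is non-zero, this form of top degree is non-zero at some point $[x]\in A$. In other words, $\ker(P_{\ga_x}-I)$ is a symplectic subspace.

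Its symplectic complement is invariant under the unipotent map $P_{\ga_x}$ and contains no non-zero fixed vector, so it is zero. Therefore $m=2n$. Then $Z_0$ is a non-empty closed submanifold of codimension zero in $\Sigma$, and $Z=\Sigma$. \qed

\section{Proof of Theorems \ref{thm:zoll} and \ref{thm:symmetric}}
\label{sec:main}

\subsection{Idea of the proof}

Let $N_k$ count the min-max values of the action functional up to the $k$th critical level. Every critical level is a copy of the same equiperiodic set $Z$. By Proposition \ref{prop:LS}, the increment $N_k-N_{k-1}$ is bounded by the index of the part of $Z$ where $\mi/2$ is at most about $N_k/k$. If $Z\neq\Sigma$, Theorem \ref{thm:bound} makes this index smaller than $N_k/k$ by a definite amount. A positive sequence cannot have increments that stay a definite amount below their own average.

\subsection{Proof of the theorems}

Set $\ep=0$ in the case of Theorem \ref{thm:zoll} and $\ep=1/2$ in the case of Theorem \ref{thm:symmetric}. Let $T$ be the period in the hypothesis, and define
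\[
\kappa_k=k-\ep,\qquad t_k=\kappa_kT,\qquad Z=\{z\in\Sigma;\ \vr_{t_1}(z)=e^{2\pi i\ep}z\}.
\]
If $\vr_t(z)=-z$, then $z$ lies on a symmetric closed orbit and $t$ is an odd multiple of half its minimal period. Hence, in both cases, the equation
\begin{equation}
\label{eq:boundary}
\vr_t(z)=e^{2\pi i\ep}z,\qquad z\in\Sigma,\ t>0,
\end{equation}
holds precisely when $z\in Z$ and $t=t_k$ for some $k\geq1$. The set $Z$ is equiperiodic with period $T$, and its simple orbits satisfy $\mu\geq n+2$. It suffices to prove that $Z=\Sigma$. Arguing by contradiction, we assume that $Z\neq\Sigma$.

For $r\in\R$, put
\[
J(r)=\ind\{z\in Z;\ \mi(\ga_z)\leq2r\}.
\]
The set in braces is compact because the mean index is continuous on $Z$. The function $J$ is non-decreasing, takes values in $\{0,\dots,n+1\}$, and is continuous from the right by the continuity of the index.

Suppose that $J$ takes a value $j\geq1$, and let $r_j$ be the least $r$ with $J(r)=j$. Since $Z\neq\Sigma$, Theorem \ref{thm:bound} gives $r_j>j$. There are finitely many such $j$, so for all sufficiently small $\delta>0$ we have $r_j\geq j+2\delta$ for each of them. It follows that
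\begin{equation}
\label{eq:gap}
J(r+\delta)\leq r-\delta\qquad\text{for every } r\geq\delta.
\end{equation}

We next describe a finite-dimensional model for the action functional. Given an integer $L\geq1$, let $E$ be the space of maps
\[
x(s)=\sum_{m\in\ep+\Z,\ |m|\leq L}x_me^{2\pi ims},\qquad x_m\in\C^{n+1},
\]
and let $S(E)$ be its unit sphere. The circle $\R/\Z$, for $\ep=0$, or $\R/2\Z$, for $\ep=1/2$, acts by translation in $s$. There are exactly $L$ positive frequencies $m$. Choose $c_1,c_2>0$ such that $c_1|z|^2\leq H(z)\leq c_2|z|^2$.

\begin{lemma}
\label{lemma:model}
Let $t_*>0$. For every sufficiently large $L$, there is a $C^1$ function $(t,x)\mapsto a_t(x)$ on $(0,t_*]\times E$ with the following properties.
\begin{itemize}
\item[(i)] Each $a_t$ is invariant and positively homogeneous of degree two, and $\partial_ta_t(x)<0$ for $x\neq0$.
\item[(ii)] $\sum(\pi m-c_2t)|x_m|^2\leq a_t(x)\leq\sum(\pi m-c_1t)|x_m|^2$.
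\item[(iii)] The set of critical points of $a_t|_{S(E)}$ with value zero is homeomorphic to the set of solutions $z$ of \eqref{eq:boundary}. Translation by $s$ corresponds to $\vr_{ts}$.
\item[(iv)] Near the critical point corresponding to $z\in Z$ and $t=t_k$, the function $f=-a_t|_{S(E)}$ is smooth. Its nullity there is at most $D:=5(n+1)$, and its Morse index is at most
\[
2(n+1)L-\kappa_k\,\mi(\ga_z)+D.
\]
\end{itemize}
\end{lemma}

By (ii), the set $\{a_t\geq0\}\subset S(E)$ contains no constant loop, and so the circle acts near it with finite isotropy groups. From now on, sets defined by inequalities on $a_t$ are subsets of $S(E)$. For $k\geq1$ with $t_{k+1}\leq t_*$, define
\[
N_k=(n+1)L-\ind\{a_{t_{k+1}}\geq0\}.
\]

\begin{lemma}
\label{lemma:count}
For $L$ sufficiently large, $\ind\{a_{t_k}>0\}=(n+1)L-N_k$ and
\[
(n+1)\Big(\frac{c_1t_{k+1}}{\pi}-1\Big)\leq N_k\leq(n+1)\Big(\frac{c_2t_{k+1}}{\pi}+1\Big).
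\]
\end{lemma}

These two lemmas are proved in Section \ref{sec:technical}. Put $\rho_k=N_k/\kappa_k$. By Lemma \ref{lemma:count}, there are $k_0\geq1$ and $b_1,b_2>0$, independent of $t_*$ and $L$, such that
\begin{equation}
\label{eq:linear}
b_1\leq\rho_k\leq b_2\qquad\text{for } k\geq k_0.
\end{equation}
Fix $\delta\leq b_1$ satisfying \eqref{eq:gap}, and enlarge $k_0$ so that $3D/(2\kappa_{k_0})\leq\delta$. Then choose $k_1$ such that
\begin{equation}
\label{eq:harmonic}
\sum_{k=k_0+1}^{k_1}\frac{\delta}{\kappa_{k-1}}>b_2.
\end{equation}
Finally, take $t_*=t_{k_1+1}$ and $L$ large enough for both lemmas.

Let $k_0<k\leq k_1$. We apply Proposition \ref{prop:LS} to $f=-a_{t_k}$ on the complement of the constant loops in $S(E)$. By Lemma \ref{lemma:model}, the critical set is $Z$, with the circle acting through a finite covering of $\R/T\Z$. Hypothesis (i) of the proposition holds with
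\[
g(z)=2(n+1)L-\kappa_k\,\mi(\ga_z),
\]
and hypothesis (ii) follows from Lemma \ref{lemma:chart}. By Lemma \ref{lemma:count} and the definition of $N_{k-1}$,
\[
l=(n+1)L-N_k\qquad\text{and}\qquad h=N_k-N_{k-1}.
\]
The condition $g(z)\geq2l-3D$ reads $\mi(\ga_z)\leq2\rho_k+3D/\kappa_k$. Using \eqref{eq:gap}, we obtain
\[
N_k-N_{k-1}\leq J\Big(\rho_k+\frac{3D}{2\kappa_k}\Big)\leq J(\rho_k+\delta)\leq\rho_k-\delta.
\]
Since $N_k-\rho_k=\kappa_{k-1}\rho_k$, this is equivalent to
\[
\rho_k\leq\rho_{k-1}-\frac{\delta}{\kappa_{k-1}}.
\]
Summing over $k$ and using \eqref{eq:linear} and \eqref{eq:harmonic}, we find that $\rho_{k_1}<0$. This contradicts \eqref{eq:linear}.

Therefore $Z=\Sigma$. Every orbit is closed with minimal period $T$, and when $\ep=1/2$ every orbit is symmetric. \qed

\section{Proofs of Technical Lemmas}
\label{sec:technical}

\subsection{Proof of Lemma \ref{lemma:model}}

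We use the saddle point reduction of Amann and Zehnder \cite{AZ}. Consider maps $y\colon\R\to\C^{n+1}$ with $y(s+1)=e^{2\pi i\ep}y(s)$, and the functional
\[
\mathcal A_t(y)=\pi\sum_{m\in\ep+\Z}m|y_m|^2-t\int_0^1H(y(s))\,ds.
\]
It is invariant under translations; when $\ep=1/2$ this uses that $H$ is even. Its critical points are the solutions of $\mathcal Dy=t\nabla H(y)$, where $\mathcal D=-i\,d/ds$. The non-zero solutions are the positive multiples of the curves $s\mapsto\vr_{ts}(z)$ with $z$ satisfying \eqref{eq:boundary}.

Since $H$ is homogeneous of degree two, $\nabla H$ is globally Lipschitz, say with constant $\Lambda$. Take $L$ with $\pi L>t_*\max(\Lambda,c_2)$. Let $\Pi$ be the $L^2$-orthogonal projection onto $E^\perp$. For $x\in E$, the equation
\begin{equation}
\label{eq:reduction}
w=t\,\mathcal D^{-1}\Pi\,\nabla H(x+w),\qquad w\in E^\perp,
\end{equation}
is the fixed point equation of a contraction in $L^2$. Its unique solution $w=w(t,x)$ belongs to the Sobolev space $W^{1,2}$ and depends continuously on $(t,x)$ in that norm. It is also equivariant and positively homogeneous in $x$.

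Write $w=w^++w^-$ according to the sign of the frequencies. The functional $\mathcal A_t(x+w^++w^-)$ is strongly convex in $w^+$ and strongly concave in $w^-$, and $w(t,x)$ is its saddle point. Define
\[
a_t(x)=\mathcal A_t(x+w(t,x)).
\]
This is a $C^1$ function, whose partial derivatives are those of $\mathcal A$ at $x+w$. In particular,
\[
\partial_ta_t(x)=-\int_0^1H(x+w)\,ds<0\qquad\text{for } x\neq0,
\]
which proves (i). By the saddle point property,
\[
\mathcal A_t(x+w^+)\leq a_t(x)\leq\mathcal A_t(x+w^-).
\]
The frequencies $m$ in $w^+$ satisfy $\pi m>c_2t$, and those in $w^-$ are negative. Together with $c_1|z|^2\leq H\leq c_2|z|^2$, this gives (ii).

The map $x\mapsto x+w$ identifies the critical points of $a_t$ with those of $\mathcal A_t$. By homogeneity, the critical points of $a_t$ lying in $S(E)$ are exactly the critical points of $a_t|_{S(E)}$ with value zero. This proves (iii).

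Let $x$ be the critical point corresponding to $z\in Z$ and $t=t_k$, and put $y=x+w$. The curve $y$ avoids the origin, so $\nabla H$ defines a smooth map from $W^{1,2}$ to $L^2$ near $y$. The implicit function theorem applied to \eqref{eq:reduction} shows that $w$, and hence $a_t$, is smooth near $x$. The Hessian of $a_t$ at $x$ is the saddle point reduction of the quadratic form of $\mathcal D-Q$, where $Q(s)=t\,d^2H(y(s))$.

The matrix $Q$ is $1$-periodic in both cases. For $\ep=1/2$ this is the observation from \cite{GM,LLZ} that $d^2H$ is even. Let $\Ga\colon[0,1]\to\Sp(2n+2)$ be the fundamental solution of $\dot\Ga=iQ\Ga$. Then
\[
\mi(\Ga)=\kappa_k\,\mi(\ga_z).
\]

We use the following index formula; see \cite{CZ} and \cite[Section 6.1]{Lo}. For periodic boundary conditions, and $L$ large in terms of $\sup\|Q\|$, the reduced quadratic form has Morse index $\frac12\dim E+\mu(\Ga)$ and nullity $\dim\ker(\Ga(1)-I)$. Here $\sup\|Q\|\leq t_*\Lambda$, so one choice of $L$ works for all critical points. This covers the case $\ep=0$.

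For $\ep=1/2$, apply the formula to $2$-periodic curves, whose frequencies lie in $\frac12\Z$. Since $Q$ is $1$-periodic, the problem splits into a $1$-periodic part and an antiperiodic part. The latter therefore has Morse index
\[
\tfrac12\dim E+\mu(\Ga^2)-\mu(\Ga).
\]

In both cases, the Hessian of $a_t$ has nullity at most $2n+2$ and Morse index at least $\frac12\dim E+\mi(\Ga)-2(n+1)$. Moreover, $\frac12\dim E\leq2(n+1)L+n+1$. So the number of its positive eigenvalues is at most
\[
2(n+1)L-\mi(\Ga)+3(n+1).
\]
The radial direction lies in the kernel of the Hessian, and hence this number is the Morse index of $-a_t|_{S(E)}$. This proves (iv). \qed

\subsection{Proof of Lemma \ref{lemma:count}}

By Lemma \ref{lemma:model}(i), the equation $a_\tau(x)=0$ defines an invariant $C^1$ function
\[
\tau\colon\{a_{t_k}>0>a_{t_{k+1}}\}\longrightarrow(t_k,t_{k+1}).
\]
It is proper. By Lemma \ref{lemma:model}(iii) it has no critical points, because \eqref{eq:boundary} has no solution with $t_k<t<t_{k+1}$.

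Fix $t$ in this interval. The flow of an invariant pseudo-gradient of $\tau$ gives an equivariant deformation retraction of $\{a_{t_k}>0\}$ onto $\{a_t\geq0\}$. Hence all of these sets have the same index. The compact sets $\{a_t\geq0\}$ decrease to $\{a_{t_{k+1}}\geq0\}$ as $t$ increases to $t_{k+1}$. The first assertion now follows from the continuity of the index.

For the second, set $t=t_{k+1}$. Let $E_c\subset E$ be the subspace of frequencies $m\geq ct/\pi$. By Lemma \ref{lemma:model}(ii), the set $\{a_t\geq0\}$ contains the unit sphere of $E_{c_2}$. Also, each of its points has a non-zero projection to $E_{c_1}$, so it maps equivariantly to the unit sphere of $E_{c_1}$. Therefore
\[
\dim_\C E_{c_2}\leq\ind\{a_t\geq0\}\leq\dim_\C E_{c_1}.
\]
For $c\in\{c_1,c_2\}$ we have $L>ct/\pi$, and $(n+1)L-\dim_\C E_c$ is $n+1$ times the number of frequencies in $(0,ct/\pi)$. This number differs from $ct/\pi$ by at most one, which gives the stated bounds. \qed

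\end{document}
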